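\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\OO{{\mathbb O}}
\def\G{{\mathcal G}}
\def\V{{\mathcal V}}
\def\AS{{\mathcal A}_{\Sigma}}
\def\z{{\mathbf z}}
\def\n{{\rm n}}
\def\Aut{{\rm Aut}}
\def\Ad{{\rm Ad}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\Sp{{\rm Sp}}
\def\GSp{{\rm GSp}}
\def\PGSp{{\rm PGSp}}
\def\Spin{{\rm Spin}}
\def\SO{{\rm SO}}
\def\Or{{\rm O}}
\def\U{{\rm U}}
\def\tr{{\rm tr}}
\def\diag{{\rm diag}}
\def\Spec{{\rm Spec}}

\title[Poles of the Spin L-function and theta lifts to $G_2$]{Poles of the Spin L-function of $\PGSp_6$ and \\ the image of the exceptional theta correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

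\begin{document}

\begin{abstract}
Over any number field, and with no temperedness assumption, we show that a cuspidal representation of $\PGSp_6$ has a non-zero theta lift to a form of $G_2$ if and only if its Spin L-function has a pole at $s=1$. The form of $G_2$ is unique and can be read off at the real places. We determine which cuspidal representations with Satake parameters in $G_2$ have the pole, and show that the others are nevertheless weak lifts from $G_2$. The main tool is a rigidity theorem for automorphic forms of rank two on groups of type $D_6$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with ad\`ele ring $\A$, and let $\pi=\otimes_v\pi_v$ be a cuspidal automorphic representation of $\PGSp_6(\A)$. Away from a finite set $S$ of places, $\pi_v$ is described by its Satake parameter $s_v$, a semisimple class in $\Spin_7(\C)$. The spin representation gives an Euler product of degree $8$,
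\[ L^S(s,\pi,\Spin)=\prod_{v\notin S}\det\big(1-{\rm spin}(s_v)q_v^{-s}\big)^{-1}. \]
Assertions about $L^S$ are always meant for all sufficiently large $S$.

Let $\iota:G_2(\C)\to\Spin_7(\C)$ be the inclusion of the stabilizer of a non-isotropic spinor. We say that $\pi$ is \emph{of type $G_2$} if $s_v$ meets the image of $\iota$ for almost all $v$. The $F$-forms of $G_2$ are the groups $\Aut(\OO)$, with $\OO$ an octonion algebra. We call $\pi$ a \emph{weak lift} of an automorphic representation $\pi'$ of $\Aut(\OO)$ if $\iota$ carries almost all Satake parameters of $\pi'$ to those of $\pi$. A candidate for $\pi'$ is the exceptional theta lift $\Theta_\OO(\pi)$, defined by the dual pair $\Aut(\OO)\times\PGSp_6$ in a group of type $E_7$.

Gan and Savin \cite{GS} proved that a pole of $L^S(s,\pi,\Spin)$ at $s=1$ forces $\Theta_\OO(\pi)\neq0$ for some $\OO$, so that $\pi$ is a weak lift of a cuspidal representation. Using an observation of Chenevier \cite{C}, they obtained the same conclusion for every \emph{tempered} $\pi$ of type $G_2$. Their method needs $F$ to be totally real, and the first arXiv version of \cite{GS} states these two results for $F=\mathbb Q$. In this paper we remove the restriction on $F$, prove the converse, identify $\OO$, and treat the non-tempered representations.

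Let $\Psi=\boxplus_i\,\mu_i\boxtimes S_{d_i}$ be the Arthur parameter of the restriction of $\pi$ to $\Sp_6$. It has dimension $7$, and is called generic if all $d_i=1$. This is the case when $\pi$ is tempered.

\begin{thm}\label{T:main}
Let $F$ be any number field and $\pi$ any cuspidal automorphic representation of $\PGSp_6(\A)$. The following are equivalent.
\begin{itemize}
\item[(i)] $L^S(s,\pi,\Spin)$ has a pole at $s=1$.
\item[(ii)] $\Theta_\OO(\pi)\neq0$ for some octonion algebra $\OO$ over $F$.
\item[(iii)] $\pi$ is of type $G_2$, and its restriction to $\Sp_6$ has a non-zero classical theta lift to the orthogonal group of the norm form of some octonion algebra $\OO$.
\item[(iv)] $\pi$ is of type $G_2$, and either $\Psi$ is generic, or $\Psi=(\tau\boxtimes S_2)\boxplus\Ad(\tau)$ for a cuspidal representation $\tau$ of $\PGL_2(\A)$ with $L(1/2,\tau)\neq0$.
\end{itemize}
If these conditions hold, then the pole is simple. The algebra $\OO$ in (ii) and (iii) is unique: $\OO_v$ is non-split exactly when $v$ is real and $\pi_v$ is a holomorphic discrete series. Every irreducible summand $\pi'$ of $\Theta_\OO(\pi)$ is cuspidal and lifts weakly to $\pi$. At every finite place, the L-parameter of $\pi_v|_{\Sp_6}$ is the image of that of $\pi'_v$ under $G_2(\C)\to\SO_7(\C)$.
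\end{thm}

There are cuspidal representations of type $G_2$ for which these conditions fail; see the remark at the end of the paper. For them we have the following.

\begin{thm}\label{T:weak}
A cuspidal representation $\pi$ of $\PGSp_6(\A)$ is of type $G_2$ if and only if it is a weak lift of an automorphic representation $\pi'$ of some $\Aut(\OO)$. One can take $\pi'$ to be cuspidal, except possibly when $\Psi=(\tau\boxtimes S_2)\boxplus\Ad(\tau)$ with $L(1/2,\tau)=0$.
\end{thm}

In the excepted case all $\Theta_\OO(\pi)$ vanish, and we do not decide whether a cuspidal $\pi'$ exists. Arthur's conjecture for $G_2$ predicts that there is none when $\tau$ has no discrete series component and $\epsilon(1/2,{\rm Sym}^3\tau)=-1$. We also do not compare L-parameters at the archimedean places.

Before \cite{GS}, cases of (i)$\Rightarrow$(ii) were established in \cite{GJ}, \cite{GG09} and \cite{PS}; see also \cite{CLR}. For generic $\Psi$, weak lifts can be studied by passing to a globally generic representation, as in the work of Chenevier and Gan on the spin lifting \cite{CG} and in the descent of Hundley and Liu \cite{HL}. This gives no information on the theta lift of $\pi$ itself.

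\medskip
The proof has three parts.
\begin{itemize}
\item[(1)] A rigidity theorem for automorphic forms on a group $G_D$ of type $D_6$ attached to a quaternion algebra $D$ (Theorem \ref{T:rigid}).
\item[(2)] Pollack's integral \cite{P} for the Spin L-function. As \cite{P} is written over $\mathbb Q$, we prove what we need over $F$, with a new and short proof of the unramified identity.
\item[(3)] The Rallis inner product formula \cite{GQT} and Arthur's classification \cite{A}. The results on which \cite{A} was conditional are supplied by the preprints \cite{AGIKMS} and \cite{HD}. The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii), the determination of $\OO$ and Theorem \ref{T:sw} below do not use \cite{A}.
\end{itemize}

To explain (1), consider the two see-saws
\[
\xymatrix{\Aut(\OO)\ar@{-}[dr]\ar@{-}[d]&G_D\ar@{-}[d]\\ D^1\ar@{-}[ur]&\PGSp_6}
\qquad\qquad
\xymatrix{\Or(V)\ar@{-}[dr]\ar@{-}[d]&G_D^{sc}\ar@{-}[d]\\ \U(V)\ar@{-}[ur]&\Sp_6}
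\]
where $V$ is a hermitian plane over $D$. The first is that of \cite{GS}, and the second is classical. They produce the theta lifts of the trivial representations of $D^1$ and $\U(V)$; we write $\Theta_\OO(1)$ for the former. A third space $\mathcal E_D$ consists of residues of the Siegel Eisenstein series on $G_D$. All three have the same components at almost all places. The rigidity theorem says that such a space is determined by the set of its non-zero Fourier coefficients of rank two. No archimedean theta lift has to be computed, and this is why complex places cause no difficulty. In particular, the Siegel-Weil formula of \cite{GS} holds in general.

\begin{thm}\label{T:sw}
Let $D$ be a quaternion algebra over any number field. The spaces $\mathcal E_D$ and $\Theta_\OO(1)$ are square integrable, and their $L^2$-closures satisfy
\[ \overline{\mathcal E_D}=\bigoplus_{\OO\supset D}\overline{\Theta_\OO(1)}, \]
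where $\OO$ runs over the isomorphism classes of octonion algebras containing $D$. The summands are irreducible.
\end{thm}

The first see-saw then leads from (i) to (ii), and the second from (ii) to (iii).

\section{Groups}

For a group $\G$ over $F$ we put $[\G]=\G(F)\backslash\G(\A)$. Automorphic representations are taken to consist of smooth vectors. We fix a non-trivial character $\psi$ of $F\backslash\A$.

\subsection{Jordan algebras}
Let $F\subset D\subset\OO$ be composition algebras of dimensions $1$, $4$, $8$, with norm $\n$. For $C=F,D,\OO$, let $J_C$ be the Jordan algebra of matrices
\[ A=\begin{pmatrix}a&x&\bar z\\ \bar x&b&y\\ z&\bar y&c\end{pmatrix},\qquad a,b,c\in F,\quad x,y,z\in C. \]
It has a cubic form $\det$, an adjoint $A\mapsto A^\#$ and a trace form. The trace form defines projections $J_\OO\to J_D\to J_F$. A non-zero $A$ has rank one when
\begin{equation}\label{E:rank1}
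\n(x)=ab,\quad\n(y)=bc,\quad\n(z)=ca,\quad c\bar x=yz,\quad a\bar y=zx,\quad b\bar z=xy.
\end{equation}

For $T=\diag(a,b,c)$ with $abc\neq0$, let $D_T$ be the quaternion algebra with anticommuting generators $x,y$ such that $x^2=-ab$ and $y^2=-bc$. Setting $z=-xy/b$ gives a rank one element $A_T\in J_{D_T}$ above $T$. By (\ref{E:rank1}), the rank one elements of $J_\OO$ above $T$ are the images of $A_T$ under the embeddings $D_T\to\OO$. If such embeddings exist, $\Aut(\OO)(F)$ permutes them transitively, and the stabilizer is the norm one group $D_T^1$.

\subsection{Dual pairs}
We use the groups of \cite[\S2]{GS}. The adjoint group $G_\OO$ of type $E_7$ attached to $J_\OO$ contains the dual pairs $\Aut(\OO)\times\PGSp_6$ and $D^1\times G_D$. The inclusion $\PGSp_6\subset G_D$ does not depend on $\OO$. The groups $\PGSp_6\subset G_D\subset G_\OO$ have compatible parabolic subgroups $P_C=M_CN_C$, with $N_C\cong J_C$ for $C=F,D,\OO$. Each $M_C$ contains a $\mathbb G_m$ acting on $J_C$ by scalars, and $M_\OO(F)$ is transitive on the rank one elements of $J_\OO$.

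Let $W$ be the symplectic space of dimension $6$. The simply connected cover $G_D^{sc}$ is the spin group of the skew-hermitian space $W\otimes D$, and $\Sp(W)$ maps to it in the natural way. Its Siegel Levi subgroup is
\[ \tilde M=\{(g,t)\in\GL_3(D)\times\mathbb G_m:{\rm Nrd}(g)=t^2\}. \]

\subsection{Fourier coefficients}\label{SS:fourier}
Let $\G$ be one of these groups, with parabolic subgroup $MN$ and $N\cong J$. An element $B\in J$ defines the character $\psi_B(X)=\psi(\tr(B\circ X))$ of $N$, and we define $B\cdot m$ by $\psi_{B\cdot m}(n)=\psi_B(mnm^{-1})$. The Fourier coefficients of a smooth function $\varphi$ on $[\G]$ satisfy $\varphi_{B\cdot\gamma}(g)=\varphi_B(\gamma g)$ for $\gamma\in M(F)$.

For a Schwartz-Bruhat function $\xi$ on $N(F_S)$, put $(\xi*\varphi)(g)=\int\xi(n)\varphi(gn)\,dn$ and $\hat\xi(B)=\int\xi(n)\psi_B(n)\,dn$. Then
\begin{equation}\label{E:conv}
(\xi*\varphi)_B(mg)=\hat\xi(B\cdot m)\,\varphi_B(mg)\qquad(m\in M(F_S),\ g\in\G(\A^S)).
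\end{equation}
Being absolutely almost simple, $\G$ has weak approximation \cite[\S7.3]{PR}. Hence $\varphi$ is determined by the restrictions of its Fourier coefficients to $\G(\A^S)$. In particular,
\begin{equation}\label{E:kill}
\text{if $\hat\xi(B)=0$ for all $B$ with $\varphi_B\neq0$, then $\xi*\varphi=0$.}
\end{equation}

\subsection{Elements of rank two}\label{SS:rank2}
Let $d$ be the number of real places at which $D$ ramifies. Every rank two element of $J_D$ is $\GL_3(D)$-conjugate to some $B=\diag(a,b,0)$. Since $\diag(1,1,D^\times)$ fixes $B$, the orbits of $\GL_3(D)$ and of $\tilde M(F)$ coincide. By the Hasse principle for hermitian forms, they are classified by the signatures at those $d$ places, so there are $3^d$ of them. The stabilizer is
\[ \tilde M_B\cong\big(\U(\langle a,b\rangle)\times D^1\times\mathbb G_m\big)\ltimes\mathbb G_a^8, \]
and it has weak approximation, because the first two factors are simply connected.

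Let $\OO_B\supset D$ be the octonion algebra with norm form $\langle1,ab\rangle\otimes\n_D$. It depends only on the orbit of $B$, and it records the signs of $ab$ at the $d$ places. Thus each fibre of $B\mapsto\OO_B$ lies in a single $M_D(F)$-orbit. Every $\OO\supset D$ is of the form $\OO_B$.

\section{Small representations}

\subsection{Local results}\label{SS:local}
Let $v$ be a finite place at which $D$ splits. Let $I_v(s)$ be the degenerate principal series of $G_D(F_v)$ attached to $P_D$, with the trivial representation as a quotient at $s=5$. Let $\Pi_v$ be the minimal representation of $G_\OO(F_v)$. We use the following facts from \cite{We}, \cite{HS} and \cite[\S\S3--4]{GS}.
\begin{itemize}
\item $I_v(-1)$ has length two. Its unique irreducible submodule $\Sigma_v$ is spherical, and is the unique irreducible quotient of $I_v(1)$. The same holds for $G_D^{sc}(F_v)$.
\item $(\Sigma_v)_{N_D,\psi_B}$ is zero if $B$ has rank three, and is a line if $B$ has rank two.
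\item $(\Pi_v)_{N_\OO,\psi_A}$ is zero if $A$ has rank at least two, and is a line if $A$ has rank one.
\item The space of $D^1(F_v)$-coinvariants of $\Pi_v$ is isomorphic to $\Sigma_v$.
\end{itemize}

\begin{lemma}\label{L:exp}
Every exponent of the normalized Jacquet module of $\Sigma_v$ along a Borel subgroup is negative on all fundamental coweights.
\end{lemma}

\begin{proof}
By the geometric lemma, the $32$ exponents $\lambda=(\lambda_1,\dots,\lambda_6)$ of $I_v(-1)$ are the shuffles of $(-3,-2,\dots,2-k)$ with $(-2,-1,\dots,k-3)$, for $k=0,2,4,6$. The single exponent with $k=6$ belongs to the irreducible submodule of $I_v(1)$, which is the other constituent. For $k=0,2,4$, all partial sums of both sequences are negative, so the same holds for $\lambda$. In these three cases the total sum is $-3,-9,-7$ and $\lambda_6$ is at least $2,-1,-2$. Hence $\lambda_1+\dots+\lambda_5-\lambda_6<0$ as well.
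\end{proof}

\subsection{Eisenstein series}\label{SS:eis}
Let $E_D(s,\Phi)$ be the Eisenstein series attached to a holomorphic section $\Phi$ of the global degenerate principal series $I(s)$ of $G_D$. We allow smooth sections, for which see \cite{La}. By \cite[Theorem 6.4]{HS}, the pole at $s=1$ is at most simple, and the space $\mathcal E_D$ of residues, pulled back to $G_D^{sc}$, is the co-socle of $I(1)$. Its component at almost every place is $\Sigma_v$. At a real place where $D$ ramifies, the co-socle has three summands \cite[\S7]{GS}.

In the same way, the residues at $s=5$ of the Siegel Eisenstein series on $G_\OO$ form the global minimal representation $\Pi_\OO$. It consists of functions of uniform moderate growth, and its finite components are the $\Pi_v$.

\subsection{Global lifting}\label{SS:lift}
The space $\Theta_\OO(\pi)$ is spanned by the functions
\[ \theta(f,\phi)(h)=\int_{[\PGSp_6]}f(gh)\overline{\phi(g)}\,dg\qquad(f\in\Pi_\OO,\ \phi\in\pi) \]
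on $[\Aut(\OO)]$. These functions are cuspidal. For non-split $\OO$ there is nothing to prove. For split $\OO$ this is \cite[Theorem 3.1]{GJ}, whose proof does not use genericity; see \cite[\S8]{GS} and \cite[Proposition 5.2]{GG09}. If $\pi'$ is an irreducible summand of $\Theta_\OO(\pi)$, then $\pi'_v\otimes\pi_v$ is a quotient of $\Pi_v$, and $\pi$ is a weak lift of $\pi'$ by \cite[Theorem 1.1]{SW}.

The space $\Theta_\OO(1)$ consists of the functions
\[ \Theta(f)(g)=\int_{[D^1]}(\z f)(hg)\,dh\qquad(f\in\Pi_\OO) \]
on $[G_D]$. Here $\z=1$ if $D$ is a division algebra. If $D$ is split, $\z$ is the element of the Bernstein center of $D^1(F_{v_0})$, for a finite place $v_0$, constructed over any number field in \cite[\S6]{GS}. We scale it to act by $1$ on the trivial representation. Then $(\z f)(hg)$ decreases rapidly in $h$ and has moderate growth in $g$, and $\Theta(f)$ has uniform moderate growth. On any given vector, $\z$ acts as a compactly supported measure on $D^1(F_{v_0})$ of total mass $1$.

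\section{Rigidity}

Let $\G$ be $G_D$ or $G_D^{sc}$. Let $\AS$ be the space of smooth functions of uniform moderate growth on $[\G]$ which, for almost all $v$, are spherical at $v$ and generate a multiple of $\Sigma_v$. No finiteness condition is imposed at infinity. For $\V\subset\AS$, let $\Spec(\V)$ be the set of rank two $B\in J_D$ such that $\varphi_B\neq0$ for some $\varphi\in\V$.

The arguments of this section are modelled on the proof of strong multiplicity one for $\GL_2$ by means of Kirillov models. They are close in spirit to the work of Howe \cite{Ho} and of Kobayashi and Savin \cite{KS}.

\begin{lemma}\label{L:nonempty}
A non-zero $\varphi\in\AS$ has no Fourier coefficient of rank three, and has a non-zero coefficient of rank two.
\end{lemma}

\begin{proof}
The first claim is local. Suppose the second fails, and choose $v$ such that $\varphi$ generates $\Sigma_v$. By (\ref{E:kill}), every $\xi\in C_c^\infty(N_D(F_v))$ with $\hat\xi$ supported in rank $\geq2$ kills $\Sigma_v$. But for $B$ of rank two, $\xi$ acts on the line $(\Sigma_v)_{N_D,\psi_B}$ by $\hat\xi(B)$.
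\end{proof}

\begin{lemma}\label{L:key}
Let $\varphi,\varphi'\in\AS$, and let $B$ be of rank two with $\varphi_B(1)\neq0$. For $S$ large, there are Schwartz-Bruhat functions $\xi,\xi'$ on $N_D(F_S)$ such that
\[ \xi*\varphi=\xi'*\varphi'\qquad\text{and}\qquad\hat\xi'(B)=1. \]
\end{lemma}

\begin{proof}
Take $S$ to contain the archimedean places and the exceptional places of $\varphi$ and $\varphi'$. Up to scalars, $\otimes_{v\notin S}\Sigma_v$ has at most one $\psi_B$-equivariant functional. Hence there is a function $w$ on $\G(\A^S)$ with
\begin{equation}\label{E:fact}
\varphi_B(g_Sg^S)=\varphi_B(g_S)\,w(g^S),\qquad\varphi'_B(g_Sg^S)=\varphi'_B(g_S)\,w(g^S).
\end{equation}
Consider the smooth function $r=\varphi'_B/\varphi_B$ on the open set $\mathcal U=\{m\in\tilde M(F_S):\varphi_B(m)\neq0\}$. For $\gamma\in\tilde M_B(F)$ we have $\varphi_B(m)=\varphi_B(\gamma_Sm)w(\gamma^S)$, and likewise for $\varphi'$. Taking $m=1$ shows that $w(\gamma^S)\neq0$. Thus $\mathcal U$ and $r$ are left invariant under $\tilde M_B(F)$, and hence under $\tilde M_B(F_S)$ by weak approximation.

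The map $m\mapsto B\cdot m$ is a submersion into the manifold of elements of $J_D(F_S)$ all of whose components have rank two. So $B\cdot\mathcal U$ is open in that manifold, and $r(m)=\rho(B\cdot m)$ for a smooth function $\rho$ on $B\cdot\mathcal U$.

Let $B'\in J_D(F)$ lie in $B\cdot\mathcal U$. It has the same signatures as $B$, so $B'=B\cdot\gamma$ with $\gamma\in\tilde M(F)$, and then $\gamma_S\in\mathcal U$. For $g\in\G(\A^S)$, (\ref{E:fact}) gives
\[ \varphi'_{B'}(g)=\varphi'_B(\gamma_S)\,w(\gamma^Sg)=\rho(B')\,\varphi_{B'}(g). \]

Now choose a neighborhood of $B$ in $J_D(F_S)$ so small that all components of its points have rank $\geq2$, that its points of rank two lie in $B\cdot\mathcal U$, and that $\rho$ extends smoothly to it. Take $\hat\xi'$ smooth and compactly supported there, with $\hat\xi'(B)=1$, and put $\hat\xi=\rho\,\hat\xi'$. By (\ref{E:conv}) and Lemma \ref{L:nonempty}, all Fourier coefficients of $\xi*\varphi$ and $\xi'*\varphi'$ agree on $\G(\A^S)$. So the two functions are equal.
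\end{proof}

\begin{prop}\label{P:L2}
Every element of $\AS$ is a smooth vector in $L^2([\G])$.
\end{prop}

\begin{proof}
Let $X$ lie in the center of the enveloping algebra at infinity. In the situation of Lemma \ref{L:key} we also have $\xi*X\varphi=\xi'*X\varphi'$. Taking $B$-coefficients at $1$ in both identities gives
\[ (X\varphi')_B(1)=c_B\,\varphi'_B(1),\qquad c_B=(X\varphi)_B(1)/\varphi_B(1). \]
As $\varphi'$ is arbitrary, the $B$-coefficient vanishes identically on $(X-c_B)\AS$. Let $B$ run over representatives of the finitely many orbits in $\Spec(\AS)$. By Lemma \ref{L:nonempty}, $\prod_B(X-c_B)$ kills $\AS$. Thus $\AS$ consists of smooth automorphic forms.

The constant term along an $F$-parabolic subgroup factors through the Jacquet module of $\Sigma_v$, for almost every $v$. So the real parts of its central exponents are restrictions of the exponents in Lemma \ref{L:exp}. By the criterion of Langlands \cite[I.4.11]{MW}, the $K_\infty$-finite elements of $\AS$ are square integrable. The general case follows from the finiteness theorem of Harish-Chandra and the theorem of Casselman and Wallach.
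\end{proof}

Smooth vectors in $L^2$ have uniform moderate growth. Therefore $\AS$ is stable under the orthogonal projection onto any closed invariant subspace. Note also that $\varphi\mapsto\varphi_B$ is continuous from $L^2([\G])$ to $L^2_{\rm loc}(\G(\A))$. So a coefficient which vanishes on a space vanishes on its closure.

\begin{thm}\label{T:rigid}
Let $\V_1,\V_2\subset\AS$ be $\G(\A)$-stable subspaces with $\Spec(\V_1)\subset\Spec(\V_2)$.
\begin{itemize}
\item[(a)] $\V_1$ is contained in the $L^2$-closure of $\V_2$.
\item[(b)] Let $H=\PGSp_6$ if $\G=G_D$, and $H=\Sp_6$ if $\G=G_D^{sc}$. Let $\phi$ be a cusp form on $H$. If $\int_{[H]}\varphi\bar\phi$ vanishes for all $\varphi\in\V_2$, then it vanishes for all $\varphi\in\V_1$.
\end{itemize}
\end{thm}

\begin{proof}
(a) Let $\V$ be the projection of $\V_1$ to $\V_2^\perp$. It lies in $\AS$ and in $\V_1+\overline{\V_2}$, so $\Spec(\V)\subset\Spec(\V_2)$. If $\V\neq0$, Lemma \ref{L:nonempty} provides $B$, $\varphi'\in\V$ and $\varphi\in\V_2$ with $\varphi_B(1)\varphi'_B(1)\neq0$. The function $\xi*\varphi=\xi'*\varphi'$ of Lemma \ref{L:key} lies in $\overline{\V_2}\cap\V_2^\perp=0$. But its $B$-coefficient at $1$ is $\varphi'_B(1)\neq0$.

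(b) For $\alpha\in C_c^\infty(\G(\A))$ one has $|(\alpha*\varphi)(g)|\leq C\|g\|^k\|\varphi\|_{L^2}$, with $C$ and $k$ independent of $\varphi$. Hence $\varphi\mapsto\int_{[H]}(\alpha*\varphi)\bar\phi$ is continuous on $L^2$. It vanishes on $\V_2$, and so on $\V_1$. Now let $\alpha$ tend to the Dirac measure.
\end{proof}

\section{Siegel-Weil formula}

\subsection{The exceptional theta integral}

\begin{prop}\label{P:exc}
$\Theta_\OO(1)$ lies in $\AS$, and $\Spec(\Theta_\OO(1))=\{B:\OO_B\cong\OO\}$.
\end{prop}

\begin{proof}
The map $f\mapsto\Theta(f)$ is $D^1(F_v)$-invariant, so the first claim follows from \S\ref{SS:local}.

Let $B=\diag(a,b,0)$. As in \cite[\S5]{GS}, the $B$-coefficient of $f$ along $N_D$ is $\sum_Af_A$, where $A$ runs over the rank one elements of $J_\OO$ above $B$. The entries $x,y,z$ of such an $A$ lie in $D^\perp$, and $D^\perp D^\perp\subset D$. So (\ref{E:rank1}) says that $y=z=0$ and $\n(x)=ab$. By Witt cancellation, there is a solution if and only if $\OO\cong\OO_B$. In that case $D^1(F)$ acts simply transitively on the solutions.

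Fix a solution $A$, and $f$ with $f_A(1)\neq0$. The map $h\mapsto A\cdot h$ is a closed embedding of $D^1$ in $J_\OO$. Let $S$ be large and $v\notin S$. Since $f$ is spherical at $v$, we have $f_A(h)=0$ unless $A\cdot h_v$ is integral. In that case $h_v$ is integral, and so fixes $f$. By (\ref{E:conv}), we may replace $f$ by some $\xi*f$ so that $f_A$ is non-negative, non-zero and compactly supported on $D^1(F_S)$, and hence on $D^1(\A)$. Then
\[ \Theta(f)_B(1)=\int_{D^1(\A)}(\z f)_A(h)\,dh=\int_{D^1(\A)}f_A(h)\,dh>0.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sw}]
All the spaces lie in $\AS$, so they are square integrable. The pull-back of $\mathcal E_D$ to $G_D^{sc}$ has at least $3^d$ irreducible summands. By Lemmas \ref{L:nonempty} and \ref{L:key}, their spectra are non-empty and disjoint. As there are only $3^d$ orbits, $\Spec(\mathcal E_D)$ contains every element of rank two. By Proposition \ref{P:exc}, so does the spectrum of $\sum_\OO\Theta_\OO(1)$. By Theorem \ref{T:rigid}(a), the two spaces have the same closure.

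The sum is direct because the spectra of its terms are disjoint. Finally, project $\Theta_\OO(1)$ to a non-zero closed invariant subspace of its closure. The spectrum of the image is a non-empty $M_D(F)$-stable subset of $\{B:\OO_B\cong\OO\}$, so it is the whole set. Theorem \ref{T:rigid}(a) now gives the irreducibility.
\end{proof}

\subsection{The classical theta integral}
For $B=\diag(a,b,0)$, let $V_B$ be the hermitian plane $\langle a,b\rangle$ over $D$. Its underlying quadratic space is similar to $(\OO_B,\n)$. The Weil representation of $\U(V_B)\times G_D^{sc}$ acts on the Schwartz-Bruhat functions $\eta$ on $V_B^3(\A)$. We normalize it so that $N_D$ acts at a point of $V_B^3$ through the character attached to its Gram matrix. Let $\theta_\eta(h,g)$ be the theta series. For $g\in\Sp_6(\A)$, it is the restriction of the theta series of the pair $\Or(V_B)\times\Sp_6$.

If $V_B$ is anisotropic, put $\z=1$. Otherwise we regularize in the manner of Kudla and Rallis \cite{KR}, as follows. A polarization of $V_B$ realizes the Weil representation on functions on $W\otimes D$. At a finite place $v_0$ where $D$ splits, these are functions of a pair $(w_1,w_2)$ of vectors in $F_{v_0}^{12}$, and $\U(V_B)(F_{v_0})=\Sp_4(F_{v_0})$. Restriction to $w_1=0$ maps the Weil representation to a representation induced from the Klingen parabolic, with $\GL_1$ acting by $|\cdot|^4$ in the normalized sense. The trivial representation has exponents $2$ and $1$. So there is an element $\z$ of the Bernstein center which kills this induced representation and acts by $1$ on the trivial one.

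The series $\theta_{\z\eta}$, written as a sum over $W\otimes D$, then lacks the term $0$; if $D$ is split, it lacks all terms with $w_1=0$. The sum of the remaining terms decreases rapidly on a Siegel set of $\U(V_B)$, with moderate growth in $g$. Let $\Theta_B$ be the space of functions
\[ g\mapsto\int_{[\U(V_B)]}\theta_{\z\eta}(h,g)\,dh \]
on $[G_D^{sc}]$.

\begin{prop}\label{P:class}
$\Theta_B$ lies in $\AS$, and $B\in\Spec(\Theta_B)$.
\end{prop}

\begin{proof}
Let $v$ be finite with $D_v$ split. By a theorem of Rallis \cite[Ch.~3]{MVW}, the $\U(V_B)(F_v)$-coinvariants embed in the degenerate principal series of $\Or_{12}(F_v)$ at $s=-1$. On the identity component, this is the sum of $I_v(-1)$ and its outer conjugate. The image in $I_v(-1)$ has rank two, so it is $\Sigma_v$. By symmetry, the other image is the outer conjugate of $\Sigma_v$. This is again $\Sigma_v$, since the exponent $(-3,-2,-1,0,1,2)$ has a zero entry. Thus $\Theta_B\subset\AS$.

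The group $\U(V_B)(F)$ acts simply transitively on the triples $x\in V_B^3$ with Gram matrix $B$. So the $B$-coefficient at $1$ is $\int_{\U(V_B)(\A)}\eta(h^{-1}x)\,dh$, which is positive for suitable $\eta$.
\end{proof}

\section{The Spin L-function}

Put $H=\PGSp_6$, $M=M_F$ and $U=N_F$. Fix a non-degenerate diagonal $T\in J_F$, and put $D=D_T$ and $A=A_T$. Let $U_T\subset U$ be the kernel of $X\mapsto\tr(TX)$. Over $\mathbb Q$, the integral studied here is due to Pollack \cite{P}.

\subsection{The open orbit}
We use the coordinates of \cite[\S2]{P}. The group $G_D$ acts projectively, on the right, on $W_D=F\oplus J_D\oplus J_D\oplus F$. Its elements are represented by symplectic similitudes, whose factor we denote by $\nu$. The group $P_D$ is the stabilizer of the line through $w_0=(0,0,0,1)$. Writing $n(X)$ and $\bar n(Y)$ for the elements of $N_D$ and of its opposite, we have
\[ (0,0,Y,u)\,n(X)=(0,0,Y,u+\tr(Y\circ X)),\qquad w_0\,\bar n(Y)=(\det Y,Y^\#,Y,1). \]
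We identify $M$ with $\GL_3$ so that $Y\cdot m=\det(m)\,m^{-1}Y\,{}^tm^{-1}$. Then $m$ is represented by a similitude with $\nu=\det m$ which sends $(0,0,Y,u)$ to $(0,0,Y\cdot m,u)$. The modular character of $P_F$ is $|\det m|^2$.

Write $J_D=J_F\oplus J_F^\perp$. We identify $J_F^\perp$ with the space ${\rm Mat}_3$ of $3\times3$ matrices, so that $A-T$ becomes $1$ and $Y\cdot m$ becomes $Ym$. The cubic form of $J_D$ then restricts to $2\det T$ times the usual determinant.

Choose $\gamma\in G_D(F)$ taking the line of $w_0$ to that of $(0,0,A,0)$, and let $R$ be the stabilizer of the latter line in $H$. As an $\Sp_6$-module, $W_D$ has the summand $J_F^\perp\oplus J_F^\perp\cong W^3$. The component of $(0,0,A,0)$ there is a basis of the Lagrangian fixed by $P_F$. Hence $R\subset P_F$, and the formulas above give
\[ R=\mathbb G_m\ltimes U_T, \]
with $\mathbb G_m$ the center of $M$. The orbit $R\backslash H$ has dimension $15$, so it is open in $P_D\backslash G_D$. By Hilbert's Theorem 90, its points over $F$, or over any $F_v$, form a single orbit.

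\subsection{The unramified integral}
In this subsection we work over a completion $F_v$, with integers $O$, uniformizer $\varpi$ and residue field of order $q$. We assume that $2\det T$ is a unit, that $\psi_v$ has conductor $O$, and that $\gamma$ lies in the hyperspecial subgroup. Let $K=H(O)$. Put
\[ \sigma=\frac{s+5}2,\qquad t=q^{-(1+s)/2},\qquad t'=q^{-(1-s)/2}, \]
\[ c(s)=(1-q^{-s-1})(1-q^{-s-3})(1-q^{-s-5}). \]
The spherical section is $\Phi_s(g)=|\nu(g)|^\sigma\|w_0g\|^{-2\sigma}$. We need the functional equation of the Siegel series \cite{Ka}, \cite{HiS}: if $\det B\neq0$, then
\begin{equation}\label{E:siegel}
\int_{J_D}\Phi_s(\bar n(Y))\psi_B(Y)\,dY=c(s)\,|\det B|^{s/2}\,b(B,s),
\end{equation}
where $b(B,s)$ is a Laurent polynomial in $q^{s/2}$ with $b(B,s)=b(B,-s)$.

\begin{prop}\label{P:unr}
Let $\mathcal W$ be a bounded function on $H(F_v)$ with $\mathcal W(ugk)=\psi_T(u)\mathcal W(g)$ for $u\in U$ and $k\in K$. Suppose that the spherical Hecke algebra acts on $\mathcal W$ as it does on $\pi_v^K$. Then, for ${\rm Re}(s)$ large,
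\[ \int_{U_T\backslash H}\Phi_s(\gamma g)\mathcal W(g)\,dg=c(s)\,L\Big(\frac{s+1}2,\pi_v,\Spin\Big)\,\mathcal W(1). \]
\end{prop}

\begin{proof}
Let $\mathcal C$ be the space of functions $\kappa$ with $\kappa(ugk)=\overline{\psi_T(u)}\kappa(g)$ and compact support modulo $U$. Let $\kappa^{(0)}\in\mathcal C$ be supported on $UK$, with value $1$ at the identity. Put
\[ \kappa_s(g)=\int_{U_T\backslash U}\Phi_s(\gamma ug)\psi_T(u)\,du. \]
Let $\mathcal Q(X)$ be the polynomial over the Hecke algebra with Satake transform $\det(1-X\,{\rm spin})$. The integral in the proposition is $\int_{U\backslash H}\kappa_s\mathcal W$, so it suffices to prove that
\begin{equation}\label{E:goal}
\mathcal Q(t)\,\kappa_s=c(s)\,\kappa^{(0)}.
\end{equation}

\emph{Step 1: expansion in $t$.} If $\|A\cdot m\|=q^{-k}$, then
\[ \kappa_s(m)=|\det m|^\sigma\int_{F_v}\max(q^{-k},|u|)^{-2\sigma}\psi(u)\,du
=|\det m|^\sigma(1-q^{-2\sigma})\sum_{j=0}^kq^{j(2\sigma-1)}, \]
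which is zero for $k<0$. The component of $A\cdot m$ in ${\rm Mat}_3$ is $m$, so $m\in\varpi^k{\rm Mat}_3(O)$. It follows that $\kappa_s=\sum_{i\geq0}\kappa^{(i)}t^i$ with $\kappa^{(i)}\in\mathcal C$, the first term being the one defined above. Moreover, $\sum_i|\kappa^{(i)}(m)t^i|\leq4|\det m|^{{\rm Re}(\sigma)/3}$.

\emph{Step 2: passage to $\GL_3$.} Put
\[ \mathcal R\kappa(m)=|\det m|\int_{\bar U}\kappa(\bar um)\,d\bar u. \]
This map is equivariant for the Satake homomorphism from the Hecke algebra of $H$ to that of $M$. By the last estimate, it can be applied to $\kappa_s$ term by term.

The map $\mathcal R$ is injective on $\mathcal C$. Indeed, if $\bar um\in Um'K$, then $|\det m'|\leq|\det m|$, with equality only if $m^{-1}\bar um\in K$. So $\mathcal R\kappa(m)\neq0$ when $m$ is a point of the support of $\kappa$ with $|\det m|$ minimal.

Write the Hecke algebra of $\GL_3$, acting by right convolution, as $\C[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]^{S_3}$. Then $x_0=x_1x_2x_3$ sends a function $f$ to $f(\varpi^{-1}\,\cdot\,)$. The weights of the spin representation are the $x_i^{\pm1}$ for $0\leq i\leq3$. Thus $\mathcal Q$ maps to $\mathcal Q_+\mathcal Q_-$, where
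\[ \mathcal Q_\pm(X)=(1-x_0^{\pm1}X)\,\mathcal P_\pm(X),\qquad\mathcal P_\pm(X)=\prod_{i=1}^3(1-x_i^{\pm1}X). \]

Since $A$ has rank one, $(0,0,A,u)=u\,w_0\bar n(A/u)$ for $u\neq0$. Hence
\[ \mathcal R\kappa_s(m)=|\det m|^{\sigma-1}\int_{F_v}|u|^{-2\sigma}\psi(u)\,h_s(m/u)\,du, \]
where
\[ h_s(Y)=\int_{J_F}\Phi_s(\bar n(X+Y))\,dX\qquad(Y\in{\rm Mat}_3). \]
The double integral converges absolutely for ${\rm Re}(s)$ large. Indeed, the components of $(0,0,A,u)\bar n(X)$ in $W^3$ and in the last coordinate show that its norm is $\gg\max(1,|u|,\|X\|)$. Put $f_s=|\det|^{\sigma-1}h_s$. Splitting the integral according to $|u|$ gives
\[ \mathcal R\kappa_s=(1-q^{-1})\sum_{j\geq0}(tx_0)^jf_s-t'x_0^{-1}f_s, \]
and therefore
\begin{equation}\label{E:tate}
(1-tx_0)\,\mathcal R\kappa_s=(1-t'x_0^{-1})\,f_s.
\end{equation}

\emph{Step 3: a functional equation.} Let $\hat h$ denote the Fourier transform on ${\rm Mat}_3$ with kernel $\psi(\tr({}^tBY))$, and put $f_s^\vee(m)=|\det m|^{\sigma-4}\,\hat h_s({}^tm^{-1})$. We claim that
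\begin{equation}\label{E:GJ}
\mathcal P_+(t)\,f_s=\mathcal P_-(t')\,f_s^\vee.
\end{equation}
This is a form of the Godement-Jacquet functional equation. The level sets of $Y\mapsto\|w_0\bar n(Y)\|$ are compact and open. So $h_s$ is a sum of right $\GL_3(O)$-invariant Schwartz functions, convergent pointwise and in $L^1$. By M\"obius inversion on lattices, each of these is a finite combination of characteristic functions of sets $g\,{\rm Mat}_3(O)$, with $g\in\GL_3(F_v)$. With such a characteristic function in place of $h_s$, Tamagawa's identity shows that both sides of (\ref{E:GJ}) equal $|\det g|^{\sigma-1}$ times the characteristic function of $g\,\GL_3(O)$. This proves the claim.

Combining (\ref{E:tate}) and (\ref{E:GJ}), we get
\[ c(s)^{-1}\,\mathcal R\big(\mathcal Q(t)\kappa_s\big)=\mathcal Q_-(t)\,\mathcal Q_-(t')\,\big(c(s)^{-1}f_s^\vee\big). \]
Up to a left translation by an element of $\GL_3(O)$, the function $\hat h_s$ is the restriction of (\ref{E:siegel}) to $J_F^\perp$. Since $\sigma-4=(s-3)/2$, it follows that $c(s)^{-1}f_s^\vee(m)$ is a Laurent polynomial in $t$ which is even in $s$.

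So at each $m$, the right side is a Laurent polynomial invariant under $t\mapsto t'=(qt)^{-1}$. The left side is a power series in $t$ with constant term $\mathcal R\kappa^{(0)}(m)$. Both sides must therefore equal this constant. Now (\ref{E:goal}) follows from the injectivity of $\mathcal R$, applied to each coefficient.
\end{proof}

\subsection{The global integral}

\begin{thm}\label{T:pole}
$L^S(s,\pi,\Spin)$ has at most a simple pole at $s=1$. If it has a pole, then there are $D$, $\varphi\in\mathcal E_D$ and $\phi\in\pi$ with $\int_{[H]}\varphi\bar\phi\neq0$.
\end{thm}

\begin{proof}
By \cite{Li}, we have $\phi_T(1)\neq0$ for some $\phi\in\pi$ and some non-degenerate $T$, which we may take to be diagonal. Let $S$ be so large that, outside $S$, $\phi$ is spherical and Proposition \ref{P:unr} applies. By (\ref{E:conv}), we may arrange that $\phi_T$ is non-negative, non-zero and compactly supported on the center $F_S^\times$ of $M(F_S)$. By the Dixmier-Malliavin theorem, $\phi$ is a finite sum $\sum_i\xi_i*\phi_i$, with $\xi_i\in C_c^\infty(H(F_S))$ and $\phi_i\in\pi$ spherical outside $S$.

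Let $\Phi_i$ be the entire section which is spherical outside $S$, and whose $S$-component is supported on the open orbit and given there by
\[ \Phi_{i,s}(\gamma g)=\int_{F_S^\times}\int_{U_T(F_S)}|\lambda|^{-\sigma}\xi_i(u\lambda g)\,du\,d^\times\lambda. \]
Only the open orbit contributes to the restriction of $E_D(s,\Phi_i)$ to $H(\A)$. By cuspidality, the integral of $\phi_i$ over $[U_T]$ is $\sum_{\lambda\in F^\times}(\phi_i)_{\lambda T}$. So for ${\rm Re}(s)$ large,
\[ \int_{[H]}E_D(s,\Phi_i)\,\phi_i=\int_{U_T(\A)\backslash H(\A)}\Phi_{i,s}(\gamma g)\,(\phi_i)_T(g)\,dg. \]
The right side converges absolutely, since $(\phi_i)_T(m)$ is bounded and vanishes unless $T\cdot m$ is integral outside $S$. Apply Proposition \ref{P:unr} at one place after another, and insert the definition of $\Phi_i$. The result is
\[ \sum_i\int_{[H]}E_D(s,\Phi_i)\,\phi_i=\frac{L^S(\frac{s+1}2,\pi,\Spin)}{\zeta^S(s+1)\zeta^S(s+3)\zeta^S(s+5)}\int_{F_S^\times}\phi_T(\lambda)|\lambda|^{\sigma-5}\,d^\times\lambda. \]
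The last integral is entire, and positive at $s=1$. The theorem follows from \S\ref{SS:eis}, since $\mathcal E_D$ is stable under complex conjugation.
\end{proof}

\section{Arthur parameters}

The restrictions to $\Sp_6$ of the functions in $\pi$ span a sum of nearly equivalent cuspidal representations. Let $\pi_0$ be any one of them. By \cite[Theorem 1.5.2]{A}, it lies in the packet of a parameter $\Psi=\boxplus_i\,\mu_i\boxtimes S_{d_i}$ of dimension $7$ and determinant $1$. The summands are distinct, and $\mu_i$ is a self-dual cuspidal representation of some $\GL_{n_i}$, orthogonal for odd $d_i$ and symplectic for even $d_i$. For almost all $v$, the eigenvalues of $s_v$ in the standard representation are the $\alpha q_v^{(d_i-1)/2-j}$, where $0\leq j<d_i$ and $\alpha$ is a Satake eigenvalue of $\mu_{i,v}$. By \cite{JS}, $q_v^{-1/2}<|\alpha|<q_v^{1/2}$.

\subsection{Parameters of type $G_2$}

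\begin{prop}\label{P:types}
If $\pi$ is of type $G_2$, then one of the following holds.
\begin{itemize}
\item[(A)] $\Psi$ is generic.
\item[(B)] $\Psi=(\tau\boxtimes S_2)\boxplus\Ad(\tau)$, with $\tau$ cuspidal on $\PGL_2$.
\item[(C)] $\Psi=(\tau\boxtimes S_2)\boxplus S_3$, with $\tau$ cuspidal on $\PGL_2$.
\item[(D)] $\Psi=(\rho_E\boxtimes S_3)\boxplus\det\rho_E$, where $\rho_E$ is the $2$-dimensional Artin representation of an \'etale cubic algebra $E$, and $\det\rho_E\neq1$.
\end{itemize}
\end{prop}

\begin{proof}
Label the seven eigenvalues of $s_v$ in any way as $1,\beta_1^{\pm1},\beta_2^{\pm1},\beta_3^{\pm1}$. The hypothesis gives
\begin{equation}\label{E:G2}
\beta_3\ \text{or}\ \beta_3^{-1}\ \text{lies in}\ \{\beta_1\beta_2,\ \beta_1/\beta_2\}.
\end{equation}
We go through the orthogonal partitions $(d_i^{n_i})$ of $7$. The partition $(1^7)$ is case (A). For $(7)$, almost all components of $\pi_0$ are trivial, which is impossible. The partitions $(5,1^2)$ and $(3,1^4)$ violate (\ref{E:G2}), by the bound on $|\alpha|$. The partition $(3,2^2)$ gives (C), by the condition on the determinant.

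For $(2^2,1^3)$, write $\Psi=(\tau\boxtimes S_2)\boxplus\mu$ and take $\beta_1,\beta_2=\alpha q_v^{\pm1/2}$. Then (\ref{E:G2}) and the bound force $\beta_3=\alpha^{\pm2}$. So $\mu=\Ad(\tau)$ by \cite{JS}, and we are in case (B).

For $(3^2,1)$, write $\Psi=(\rho\boxtimes S_3)\boxplus\chi$. Here $\rho$ is either cuspidal of orthogonal type, or a sum of two distinct self-dual characters. In both cases $\chi=\det\rho$ cuts out a quadratic field $F'$, and $\rho$ is induced from a unitary Hecke character $\omega$ of $F'$ which is trivial on $\A^\times$. At a place split in $F'$, take $(\beta_1,\beta_2,\beta_3)=(\alpha q_v,\alpha^{-1}q_v,\alpha)$. Then (\ref{E:G2}) gives $\alpha^3=1$. The places of $F'$ above split places have density one, so $\omega^3=1$. This is case (D), with $E=F\times F'$ if $\omega=1$.
\end{proof}

\begin{lemma}\label{L:split}
In cases (C) and (D), the theta lift of $\pi_0$ to the split group $\Or(r,r)$ vanishes for $r\leq5$.
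\end{lemma}

\begin{proof}
Let $Z\subset\Sp_6$ be the root group of the highest root $2e_1$. We first show that the constant term $\phi_Z$ vanishes for all $\phi\in\pi_0$. Suppose not, and expand $\phi_Z$ along the roots $e_1\pm e_j$. By cuspidality, and since $\Sp_4(F)$ is transitive on the non-trivial characters, the coefficient supported on $e_1-e_2$ is non-zero. Expand it along $2e_2$. If a non-trivial character contributes, we have a non-zero coefficient attached to a nilpotent orbit of type $(4,1^2)$. Otherwise we expand along $e_2\pm e_3$ and then along $2e_3$, and cuspidality leaves a non-zero Whittaker coefficient. In both cases, by \cite{MW87}, the wave front set of almost every $\pi_{0,v}$ contains a nilpotent matrix $X$ with $X^3\neq0$.

On the other hand, infinitely many $\pi_{0,v}$ are constituents of representations induced from a character of a Levi subgroup, namely $\GL_2\times\SL_2$ in case (C) and $\GL_3$ in case (D). The corresponding nilradicals consist of matrices with $X^3=0$. Hence so do the wave front sets \cite{MW87}, and we have a contradiction.

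Now realize the Weil representation on functions on $W^r$. The theta integral unfolds to periods of elements of $\pi_0$ over the pointwise stabilizers of proper subspaces $W'\subset W$. If $W'$ is degenerate, the stabilizer has a conjugate of $Z$ in its center, so the period vanishes. If $W'$ is non-degenerate, the stabilizer is $\Sp(W'^\perp)$. The unipotent radical of each of its proper parabolic subgroups has a conjugate of $Z$ in its center. So the forms restrict to cuspidal functions on $\Sp(W'^\perp)$, and the period vanishes again.
\end{proof}

\begin{lemma}\label{L:holo}
In case (B), the standard L-factor $L(s,\pi_{0,v})$ is holomorphic at $s=1$ for every place $v$.
\end{lemma}

\begin{proof}
Let $e$ be the largest exponent of the representation of $\GL_7(F_v)$ attached to $\Psi_v$. Unitary generic representations have exponents less than $1/2$, so $e<1$. The L-factor is defined through the Langlands classification, and tempered factors are holomorphic for ${\rm Re}(s)>0$ \cite{Y}. So it is enough to know that the Langlands exponents of the members of the local packet are at most $e$.

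Bounds of this kind are known (see \cite{Mo}, \cite{BC}), and we recall the reason. Call a virtual representation bounded if it is a combination of standard modules with exponents at most $e$. By \cite[IV.4.13, XI.2.13]{BW}, this holds if and only if all its irreducible constituents have exponents at most $e$. The stable character attached to $\Psi_v$, or to a preimage of $\Psi_v$ on an endoscopic group, is bounded by its construction in \cite[\S2.2]{A}. Endoscopic transfer preserves boundedness, since it commutes with induction and preserves temperedness. By \cite[Theorem 2.2.1]{A} and Fourier inversion on the component group, the sum of the members attached to a given character is bounded. There is no cancellation in this sum.
\end{proof}

\subsection{Classical theta lifts}
We use four results on the pair $\Or(V)\times\Sp_6$, where $V$ has even dimension and trivial discriminant.
\begin{itemize}
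\item[(T1)] If the partial standard L-function of $\pi_0$ has a pole at $s=2$, then $\pi_0$ has a non-zero lift to some such $\Or(V)$ with $\dim V=4$. See \cite[Theorem 7.2.5]{KR}, and \cite{Y} for general $F$.
\item[(T2)] Let $\dim V=8$. If the lift of $\pi_0$ to $\Or(V)$ is non-zero, and the lifts to the smaller spaces in the Witt tower vanish, then the complete standard L-function $L(s,\pi_0)$ is holomorphic and non-zero at $s=1$ \cite{GQT}.
\item[(T3)] The representations of $\Sp_6(\R)$ which occur for $\Or(8,0)$ or $\Or(0,8)$ are exactly the holomorphic and anti-holomorphic discrete series \cite{KV}.
\item[(T4)] Suppose that an irreducible representation of $\Sp_6(\R)$ occurs for two spaces $V_1,V_2$ with distinct signatures $k_1,k_2\in4\mathbb Z$. Then $\dim V_1+\dim V_2\geq12+|k_1-k_2|$ \cite[\S7]{SZ}.
\end{itemize}

\section{Proofs of the main theorems}

\subsection{From the exceptional lift to the classical one}

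\begin{prop}\label{P:compare}
If $\Theta_\OO(\pi)\neq0$, then some $\pi_0$ has a non-zero theta lift to $\Or(\OO,\n)$.
\end{prop}

\begin{proof}
Let $\alpha=\theta(f_0,\phi)\neq0$. Being cuspidal, $\alpha$ decreases rapidly. Let $\V$ be the space of functions
\[ g\mapsto\int_{[\Aut(\OO)]}f(gh)\overline{\alpha(h)}\,dh\qquad(f\in\Pi_\OO) \]
on $[\PGSp_6]$. For $f=f_0$, the pairing of this function with $\phi$ is $\|\alpha\|^2$. Since $\pi$ is irreducible, no non-zero vector of $\pi$ is orthogonal to $\V$.

Fix a finite place $v$. By \cite{Li} and (\ref{E:conv}), some $\xi\in C_c^\infty(N_F(F_v))$ with $\hat\xi$ supported in rank three acts non-trivially on $\pi$. Its adjoint then acts non-trivially on $\V$. By (\ref{E:kill}), $\V$ has a non-zero coefficient at some non-degenerate $T$, which we take to be diagonal. So $D=D_T$ embeds in $\OO$. With $A=A_T$, the coefficient unfolds to
\[ \int_{D^1(F)\backslash\Aut(\OO)(\A)}f_A(h)\overline{\alpha(h)}\,dh. \]
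At a finite place where $D$ splits, the group $D^1(F_v)$ is perfect, so it acts trivially on the line $(\Pi_v)_{N_\OO,\psi_A}$. By strong approximation, $f_A$ is left $D^1(\A)$-invariant. Hence some translate of $\alpha$ has a non-zero integral over $[D^1]$. After translating $f_0$, we obtain
\[ \int_{[\PGSp_6]}\Theta(f_0)\,\bar\phi=\int_{[D^1]}\theta(\z f_0,\phi)=\int_{[D^1]}\theta(f_0,\phi)\neq0. \]

Integration over $[\PGSp_6]$ can be carried out by integrating first over translates of $[\Sp_6]$. So the pull-back $\V_1$ of $\Theta_\OO(1)$ to $G_D^{sc}$ pairs non-trivially with some $\pi_0$. Let $\V_2$ be the sum of the spaces $\Theta_B$ with $\OO_B\cong\OO$. By Propositions \ref{P:exc} and \ref{P:class}, $\Spec(\V_1)\subset\Spec(\V_2)$. By Theorem \ref{T:rigid}(b), one of these $\Theta_B$ pairs non-trivially with $\pi_0$. Interchanging the two integrals shows that $\pi_0$ has a non-zero lift to $\Or(V_B)$.

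Finally, $V_B$ is similar to $(\OO,\n)$. Scaling the quadratic form amounts to conjugating $\pi_0$ by an element of $\GSp_6(F)$, and this preserves the restriction of $\pi$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

(i)$\Rightarrow$(ii). By Theorem \ref{T:pole}, the pole is simple and $\pi$ pairs non-trivially with some $\mathcal E_D$. By Proposition \ref{P:exc} and Theorem \ref{T:rigid}(b), it pairs non-trivially with some $\Theta_\OO(1)$. Thus $\int_{[D^1]}\theta(\z f,\phi)\neq0$ for some $f$ and $\phi$.

(ii)$\Rightarrow$(iii). This follows, with the same $\OO$, from \S\ref{SS:lift} and Proposition \ref{P:compare}.

Next assume that (iii) holds for $\OO$, and choose $\pi_0$ with a non-zero lift. Let $v$ be real. If $\OO_v$ is non-split, then $\pi_{0,v}$ is a holomorphic or anti-holomorphic discrete series by (T3). This is what it means for $\pi_v$ to be a holomorphic discrete series. If $\OO_v$ is split, then $\pi_v$ is not of this kind, since (T3) and (T4) would give $16\geq20$. An octonion algebra is determined by its real completions, so $\OO$ is unique and is as described.

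(iii)$\Rightarrow$(iv). We use Proposition \ref{P:types}. In cases (C) and (D), Lemma \ref{L:split} shows that $\OO$ is non-split. So $\OO_v$ is non-split at some real place $v$, and $\pi_{0,v}$ is a discrete series. This rules out (D), where the infinitesimal character $(1,1,0)$ is singular. In case (C), the partial standard L-function is
\[ \zeta^S(s-1)\,\zeta^S(s)\,\zeta^S(s+1)\,L^S(s-\tfrac12,\tau)\,L^S(s+\tfrac12,\tau), \]
which has a pole at $s=2$. By (T1), $\pi_{0,v}$ occurs for a space of dimension $4$ and signature $0$ or $\pm4$. It also occurs for $\Or(8,0)$, so (T4) gives $12\geq16$. This rules out (C).

It remains to show that $L(1/2,\tau)\neq0$ in case (B). We first check the hypothesis of (T2). If $\OO$ is non-split, it is anisotropic and there is nothing to check. If $\OO$ is split, suppose that $\pi_0$ first occurs on $\Or(r,r)$ with $r\leq3$. For $r\leq2$, the unramified correspondence makes $q_v$ an eigenvalue of $s_v$ in the standard representation, contrary to the bound on $|\alpha|$. For $r=3$, the lift is cuspidal, so it has an Arthur parameter $\Psi'$, and $\Psi=\Psi'\boxplus1$ by \cite{JS}. This is impossible, since $\Ad(\tau)$ has no trivial summand. So (T2) gives $L(1,\pi_0)\neq0$. By Lemma \ref{L:holo}, it follows that
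\[ L^S(1,\pi_0)=L^S(\tfrac12,\tau)\,L^S(\tfrac32,\tau)\,L^S(1,\Ad(\tau)) \]
is non-zero. The last two factors are finite and non-zero, and the local factors of $\tau$ are finite at $1/2$. Hence $L^S(1,\pi_0)\neq0$ is equivalent to $L(1/2,\tau)\neq0$.

(iv)$\Rightarrow$(i). As in \cite{C}, a representation of type $G_2$ satisfies
\[ L^S(s,\pi,\Spin)=\zeta^S(s)\,L^S(s,\pi_0). \]
In case (B), we have just seen that the second factor is non-zero at $s=1$. In case (A), it is a product of L-functions of unitary cuspidal representations of general linear groups, and these have no zero at $s=1$.

Finally, the summands $\pi'$ are cuspidal and lift weakly to $\pi$, by \S\ref{SS:lift}. At a finite place, $\pi_v$ is the theta lift of $\pi'_v$ by Howe duality \cite{GS23a}. The assertion about L-parameters is then one of the properties of the local Langlands correspondence for $G_2$ established in \cite{GS23b}. \qed

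\subsection{Proof of Theorem \ref{T:weak}}
A weak lift is clearly of type $G_2$. Conversely, let $\pi$ be of type $G_2$. A semisimple class in $G_2(\C)$ is determined by its eigenvalues in the $7$-dimensional representation. So it suffices to find $\pi'$ whose eigenvalues are given by $\Psi$. Theorem \ref{T:main} does this in case (A), and in case (B) when $L(1/2,\tau)\neq0$. In the remaining cases we use the split group $G_2$.

In case (B), let $\GL_2$ be the Levi subgroup whose dual acts on $\C^7$ by ${\rm std}\oplus{\rm std}^\vee\oplus\Ad$. We take for $\pi'$ an irreducible constituent of the representation induced from $\tau|\det|^{1/2}$. It is automorphic by a theorem of Langlands.

In case (C), (T1) and Lemma \ref{L:split} show that $\pi_0$ lifts to $\Or(V)$, where $V$ is similar to the norm form of a quaternion division algebra $D$. The lift has Satake parameters given by $\tau\boxtimes S_2$. Pull it back to $\Spin(V)=D^1\times D^1$ and take an irreducible summand. At almost every place, one factor is trivial and the other has parameter $\Ad(\tau_v)$. By strong approximation, the trivial factor is the same one at all places. Extend the other factor to $D^\times$ and transfer it to $\GL_2$. The result has the same adjoint lift as $\tau$, so it is a twist of $\tau$ \cite{Ra}. Hence $\tau$ has at least two discrete series components.

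By Waldspurger \cite{Wa}, the packet of $\tau$ on the metaplectic cover of $\SL_2$ then contains a cuspidal representation whose theta lift to the split $\SO_3$ vanishes. By \cite{RS} and \cite{GG06}, the lift of such a representation to the split $\SO_7$ restricts to a non-zero cuspidal representation of $G_2$, with parameter $(\tau\boxtimes S_2)\boxplus S_3$.

In case (D), we use the cubic unipotent packet of $E$ \cite{GGJ}. Its members $\pi_\eta$ are indexed by the irreducible representations $\eta=\otimes_v\eta_v$ of $\prod_v\Aut(E_v)$, and they have the required Satake parameters. The member $\pi_\eta$ occurs in the discrete spectrum if $\eta$ has a non-zero $\Aut(E)$-fixed vector. Its component is supercuspidal at a finite place where $E_v$ is split and $\eta_v$ is the sign character. Take $\eta_v$ to be the sign character at two such places, and trivial elsewhere. Then $\pi_\eta$ is discrete and has a supercuspidal component, so it is cuspidal. \qed

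\medskip
\noindent{\bf Remark:} Case (C) does occur; compare \cite{BSP}. Suppose that $L(1/2,\tau)=0$ and that $\tau$ transfers to a representation $\tau^D$ of a quaternion division algebra. The Fourier coefficients of the theta lift of $\tau^D\boxtimes1$ from ${\rm GSO}(D)$ to $\GSp_4$ factor through toric periods of $\tau^D$, and these vanish by Waldspurger's formula. The lift to $\GSp_6$ is then non-zero and cuspidal, and its spin parameter is $(\tau\boxtimes S_2)\boxplus S_3\boxplus1$. By Theorems \ref{T:main} and \ref{T:weak}, each of its summands is a weak lift of a cuspidal representation of $G_2$, although all of its exceptional theta lifts vanish. So the condition that $\pi$ be a weak lift of a cuspidal representation cannot be added to the list in Theorem \ref{T:main}.

\end{document}
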